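# Odd minors and group-labelled subdivisions have the half-integral Erdős–Pósa property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every graph H, odd H-minors have the half-integral Erdős–Pósa property. This answers a question of Gollin and Wiederrecht. More generally, the property holds for rooted subdivisions of any fixed graph in which every subdivided edge has a prescribed value in an arbitrary finite group. The proof reduces to unbreakable graphs by gadget replacement, following Chekan et al. In an unbreakable graph, we show that any two linkages can be rerouted to share only boundedly many vertices.

## 1. Introduction

A *k-packing* is a list of k subgraphs such that every vertex lies in at most two of them. A family of subgraphs has the *half-integral Erdős–Pósa property* if there is a function f such that every graph has either a k-packing of members of the family, or a set of at most f(k) vertices meeting them all. We allow repetitions in a packing; replacing k by 2k gives k distinct members.

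### Previous results

Reed [16] proved the property for odd cycles. Two separate lines of work followed.

* **Arbitrary graphs, without labels.** Liu [12] proved the property for subdivisions of any fixed graph, even with branch vertices in prescribed sets. This implies Thomas's conjecture that H-minors have the property.
* **Labels, for one cycle or one path.** Huynh, Joos and Wollan [9] treated cycles that are non-null in two groups, and conjectured the same for any number of groups. Gollin et al. [6] and Kwon and Yoo [11] treated cycles and A-paths under unoriented abelian labellings. Chekan et al. [1] treated non-null S–T paths over finite groups.

Gollin and Wiederrecht [7, §9] noted that odd H-minors have the integral Erdős–Pósa property exactly when H is planar and bipartite. They asked whether the half-integral property holds for every (connected) H, that is, whether Liu's theorem extends to odd minors.

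### New results

Let Γ be a finite group, not necessarily abelian. In a *Γ-labelled graph*, the two orientations of each edge carry mutually inverse elements of Γ. The *value* of a walk is the product of its labels. Loops and parallel edges are allowed.

A *pattern* is a nonempty graph H with oriented edges and a map γ: E(H) → Γ. A *host* is a Γ-labelled graph G with sets R_v ⊆ V(G) for v ∈ V(H). A *copy* is a subdivision of H in G in which the branch vertex of each v lies in R_v, and the path or cycle replacing each edge e has value γ(e).

**Theorem 1.** For every finite group, pattern and integer k, there is f such that every host has either a k-packing of copies, or a set of at most f vertices meeting all copies.

**Corollary 2.** The following families have the half-integral Erdős–Pósa property:

1. odd H-minors, for every graph H;
2. subdivisions of H with a prescribed parity for each edge, including totally odd subdivisions;
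3. cycles that are non-null in each of the fixed finite groups Γ₁, …, Γ_t;
4. S–T paths with values in a prescribed subset of a finite group.

Item 1 answers the question in [7]. Theorem 1 contains the main half-integral theorems of [1], [12] and [16]. Item 3 proves the conjecture of [9] for finite groups, with a bound depending on the groups. We do not treat infinite groups or unoriented constraints such as length modulo 3, and we obtain no explicit bound on f.

### Method

A *linkage* is a union of disjoint paths, each with a chosen direction. One-vertex paths are allowed. Its *order* is the number of paths. Two linkages are *equivalent* if their paths have the same ends and the same values.

For a nondecreasing function q, a graph is *q-unbreakable* if every separation (A,B) satisfies min(|A|,|B|) ≤ q(|A∩B|).

We take two ideas from [1]. Gadget replacement makes a smallest counterexample unbreakable, and congestion two comes from overlaying two systems of disjoint paths. The following theorem makes the overlay work for arbitrary patterns.

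**Theorem 3.** For all Γ, q and p there is c such that any two linkages of order at most p in a q-unbreakable Γ-labelled graph are equivalent to two linkages with at most c common vertices.

A linkage is *vital* if it contains every vertex and no other linkage is equivalent to it. A second use of gadget replacement gives the following tool.

**Theorem 4.** For every finite Γ and every p, the Γ-labelled graphs with a vital linkage of order at most p have bounded treewidth.

For the trivial group this is the unique linkage theorem of Robertson and Seymour [18]. Related results for parity and for finite abelian groups appear in [10] and [8]. We prove Theorem 4 without them.

## 2. Conventions and cited results

*Shifting* by φ: V(G) → Γ replaces the label λ(u,v) by φ(u)λ(u,v)φ(v)⁻¹. It preserves equivalence of linkages. A subgraph is *null* if all its labels are 1. Every forest can be made null by a shift. Loops play no role in linkages and are ignored in §§3–7.

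A quantity is *bounded* if it is at most a function of Γ, q, p and any other parameters fixed in the statement at hand. A graph is *unbreakable* if it is q′-unbreakable for a function q′ determined by the same data. We use these elementary facts.

* **(U1)** G is unbreakable if and only if, for every bounded set X, all but boundedly many vertices of G−X lie in one component. In particular, G−X then has boundedly many components.
* **(U2)** Unbreakability survives adding edges, and adding or deleting boundedly many vertices. It also survives attaching disjoint trees of bounded size, each meeting the graph in one vertex.
* **(U3)** A connected graph of bounded degree is unbreakable if and only if every bond (minimal nonempty edge cut) of bounded size has a side of bounded size.
* **(U4)** An unbreakable graph of bounded treewidth has bounded size, since it has a balanced separation of bounded order.
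* **(U5)** Suppose that for each i, in all but finitely many of G₁, G₂, …, every separation of order i has a side of size at most q₀(i). Then all the G_n are q-unbreakable for one function q: enlarge q₀(i) to cover the exceptions.

We also use the following reduction.

* **(R)** Suppose a linkage L of bounded order has boundedly many edges outside a subgraph G′. Then L∩G′ has bounded order, and replacing it by an equivalent linkage of G′ gives a linkage equivalent to L. If both linkages in Theorem 3 have this property, it suffices to treat their restrictions to G′.

Besides textbook results, such as the theorems of Menger, Ramsey and Higman and the grid theorem, we use the following.

**(C1) Paths with values outside a subgroup** (Pap [15]; for normal subgroups, Chudnovsky et al. [2]). Let Λ ≤ Γ and A ⊆ V(G). Either there are n disjoint paths with ends in A and values outside Λ, or at most 2n−2 vertices meet all such paths.

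**(C2) Excluded-minor structure** (Diestel, Kawarabayashi, Müller and Wollan [4, Theorem 2], with β = 3). For every t there is α such that, for every r, each K_t-minor-free graph G of sufficiently large treewidth has a set A with |A| ≤ α and a decomposition G−A = G₀ ∪ G₁ ∪ … ∪ G_n with these properties.

* G₀ has at least r vertices and is drawn in a surface of Euler genus at most α.
* The other G_i meet each other only in G₀. Each set Ω_i = V(G_i∩G₀) lies on the boundary of a disc. The interiors of these discs are disjoint from each other and from the drawing.
* At most α of the G_i, pairwise disjoint, are *vortices*. The others are *cells* and have |Ω_i| ≤ 3.
* Let w₁, …, w_s be the vertices of Ω_i for a vortex, in boundary order, and put w₀ = w₁. The vortex has a path decomposition X₁, …, X_s of adhesion at most α with X_j∩Ω_i = {w_{j−1},w_j}.
* Consecutive vertices w_{j−1}, w_j are joined by internally disjoint paths P_j with no inner vertex in G₀. Each P_j lies in one cell or in one bag of the vortex.

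The last item is property (iv) of a rich embedding in [4]: the path given there avoids the sets (X_j∩X_{j+1})∖Ω_i.

**(C3) Rooted grids** (Marx, Seymour and Wollan [14, (1.2)], with the tangle matroid of [17, §12]). For every g there is θ with the following property. If Z is contained in no small side of a tangle of order θ, then there is a g×g grid minor in which every branch set of the first column meets Z.

**(C4) Types** (see [3]). Consider monadic second-order logic (MSO), with quantification over vertex sets and edge sets. For fixed i and ρ, graphs with i named boundary vertices and a fixed finite set of labels and colours have finitely many types of quantifier rank ρ. Replacing one side of a separation by a graph of the same type preserves all sentences of rank at most ρ.

The value of a path is expressible in MSO, by guessing the value of each initial segment. The use of MSO types to reach unbreakable graphs follows [13].

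## 3. Graphs with a large clique minor

This section follows the subgroup strategy of Geelen and Gerards [5].

Let Λ ≤ Γ. A *Λ-hub of order r* consists of r disjoint trees and some *hub edges* such that, after a shift, the trees are null and any two of them are joined by a hub edge of each label in Λ. We always work in such a shift.

From a large hub we can extract the following disjoint pieces, for any given N and l:

* a *base*, which is a Λ-hub with trees B₁, …, B_N;
* *classes* U₁, …, U_l, each a Λ-hub of order N in which every leaf of a tree is an end of a hub edge of that class;
* for all i and j, a null edge from a vertex a_{ij} ∈ B_j to the j-th tree of U_i.

To do this, partition the trees and prune those in each class. Then enlarge B_j along null paths towards the pruned j-th trees. Put A_i = {a_{i1}, …, a_{iN}}.

Suppose each i is assigned a set S_i of at most s vertices outside U_i. If l ≥ (2s+1)k, there are k *compatible* indices, meaning that S_i∩U_j = ∅ for any two of them. This holds because a digraph of maximum out-degree s is (2s+1)-colourable.

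Call a set Y *free* if there is no separation (A,B) of order less than |Y| with Y ⊆ A and a tree of the hub inside B∖A.

**Lemma 5.** Suppose all labels of G lie in Λ, and G has a Λ-hub whose order is large enough in terms of m. Let Y be free with |Y| ≤ m. Then any disjoint pairs in Y can be joined by disjoint paths with any prescribed values in Λ and no inner vertex in Y.

*Proof.* Take N = m(m+2) and l = (2m+1)(m+1). It suffices to find |Y| disjoint Y–A_i paths in G−U_i for some i. These extend to distinct trees of U_i, and hub edges with suitable labels complete the connections.

If there is no such i, then for each i a set S_i of fewer than |Y| vertices separates Y from A_i in G−U_i. Choose m+1 compatible indices. Let B\* be the union of m base trees that avoid the corresponding sets S_i.

Since Y is free, there are |Y| disjoint Y–B\* paths. Stop each at its first vertex in B\* or in a chosen class. For some chosen i, no path stops in U_i. From its stopping point, each path can be continued to A_i while avoiding U_i∪S_i. So S_i meets all |Y| stopped paths, a contradiction. ∎

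**Lemma 6.** For every r there is x such that the following holds for every N. If G has a Λ-hub of sufficiently large order, then either

1. G has a Λ′-hub of order r for some Λ′ ⊋ Λ; or
2. for some X with |X| ≤ x, some block of G−X has, after a shift, all labels in Λ and a Λ-hub of order N.

*Proof.* Put n = |Γ|(r + r²|Γ|²) and x = 8n. We may assume N ≥ x+5. Extract a base and 4(4n+1) classes, and apply (C1) to A_i in G−U_i for each i.

Suppose we obtain n paths for some i. Extended by one edge at each end, they join disjoint pairs of trees of U_i. At least r + r²|Γ|² of them have the same value g ∉ Λ. Every element of Λ′ = ⟨Λ,g⟩ has the form h₀gh₁⋯gh_j with j ≤ |Γ| and h₀, …, h_j ∈ Λ.

Reserve one tree from each of r of these pairs. For any two reserved trees and any element of Λ′, join the trees by a path of that value, using hub edges and pairs private to this path. Add the interior of each path to its first tree, and shift. This gives outcome 1.

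Otherwise we obtain a hitting set S_i of size at most 2n for every i. Choose four compatible indices and let X be the union of their sets. Let J consist of the four classes, the base trees avoiding X, and the designated edges among these. Prune the base trees so that each leaf is an end of such an edge. Then J is 2-connected and has labels in Λ.

We claim that every ear of J in G−X has value in Λ. Suppose an ear with ends u, v does not. We first obtain a path with value outside Λ that joins two distinct trees of J, meets them only in its ends, and meets at most one other tree.

If u and v lie in different trees, use the ear itself. If both lie in a tree T, extend uTv to a path between two leaves, and take an edge leaving T at each leaf. Take also an edge from T to a tree reached by neither of these edges. One of u, v can go to this third edge while the other goes disjointly to its own leaf. This gives the path.

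One of the four classes, say U_i, contains none of the at most three trees involved. Prolong both ends of the path through their trees, and then through unused trees, to A_i. The result has value outside Λ and avoids U_i∪X, a contradiction. This proves the claim.

Let J′ ⊇ J be a maximal 2-connected subgraph of G−X whose labels can be put in Λ by shifting outside J. If J′ is not a block, it has an ear, and by maximality this ear has value outside Λ. Two disjoint paths in J′ extend it to an ear of J with value outside Λ. Hence J′ is a block, and outcome 2 holds. ∎

**Proposition 7.** There is t = t(Γ,q,p) such that Theorem 3 holds for graphs with a K_t minor.

*Proof.* Make spanning trees of the branch sets null. By Ramsey's theorem there are trees T₁, …, T_{2r} such that, for all a<b, a chosen edge from T_a to T_b has the same label. Shift the last r trees to make the edges from the first r null, and merge T_a with T_{r+a}. This gives a {1}-hub of order r.

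Choose r₁ ≫ r₂ ≫ … ≫ r_{|Γ|}. Take a largest subgroup Λ for which G has a Λ-hub of order r_{|Λ|}. Lemma 6 gives a bounded set X and a block G\* of G−X with labels in Λ. This block contains a hub as large as we need in terms of |X|, p and q.

Each component of G−X−V(G\*) has at most one neighbour in G\*, so it has bounded size. A path in G−X that leaves G\* cannot return. Also G\* is unbreakable, because its separations extend to G−X. By (R), we may therefore work in G\* with two linkages of order at most p+|X|. Put m = 8(p+|X|).

Call a separation (A,B) of G\* *small* if its order is at most m and B∖A contains a tree of the hub. Then B∖A contains all but m of the trees, so |A| is bounded. Call it *tight* if no small separation (A′,B′) with A ⊆ A′ and B′ ⊆ B has smaller order.

Take a small separation of minimum order with all ends of both linkages in A. It is tight and has order at most m/2. The edges of either linkage that have an end in B∖A form disjoint paths with ends in A∩B. Regard these as two systems of demands, each demand consisting of two ends and a value in Λ. It suffices to prove the following.

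*Suppose (A,B) is tight, d vertices of A∩B are ends in both systems, and |A∩B|+d ≤ m. Then the systems can be realized by two linkages with interiors in B∖A and boundedly many common vertices.*

If d = 0, apply Lemma 5 in G\*[B], where A∩B is free by tightness.

If d>0, choose a small separation (A′,B′) of the same order with A ⊆ A′ and B′ ⊆ B, and with A′ maximal. By tightness and Menger's theorem, disjoint paths in B∩A′ join all of A∩B to A′∩B′. Move the demands along these paths, adjusting their values.

Let x be a shared end. By tightness, x has a neighbour y ∈ B′∖A′. By maximality, (A′∪{y},B′) is tight. Move the end of the second system from x to y, and apply induction on d. The common vertices created in this step lie in the bounded set A′. ∎

## 4. Spanning subgraphs in surfaces

This section does not involve labels.

**Lemma 8.** Let J have a path decomposition with bags of size at most d, and let R ⊆ V(J). Suppose that for all i, every subset of V(J)∖R with at most i neighbours has size at most q₁(i). Then, with bounds depending only on d and q₁:

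1. every vertex connected to R is at bounded distance from R;
2. all but boundedly many vertices are covered by disjoint trees of bounded size, each containing exactly one vertex of R.

*Proof.* (1) We use induction on d, the case d = 0 being empty. Put m = q₁(2d)+2d+1, and suppose v is at finite distance greater than m from R. Let P consist of the first m vertices of a shortest path from v to R. Let X_a and X_b be the first and last bags meeting P. Let J′ be induced by the bags between them, with X_a∪X_b removed.

The components of J′ that meet P together have more than q₁(2d) vertices and at most 2d neighbours. So they meet R. Hence some neighbour of P is connected to R in J′−P.

Since P meets every bag from X_a to X_b, the graph J′−P has bags of size at most d−1. It satisfies the hypothesis with the function i ↦ q₁(i+2d+m). Induction applies.

(2) Let U be the set of vertices connected to R. It misses at most q₁(0) vertices. Let ℓ be the bound in (1) for the function i ↦ q₁(i+2d).

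Given X ⊆ V(J), delete one bag containing each vertex of X. This leaves at most |X|+1 parts, each with at most 2d neighbours. In each part, all but q₁(2d) vertices reach R by a path of length at most ℓ. So, for a bounded integer C, at most C|X| vertices of U have no such path in J−X.

Form the layered network with ℓ+1 copies of V(J) that represents walks of length at most ℓ. Give each vertex capacity C, put a unit supply at each vertex of U in the first layer, and make all copies of R sinks. The inequality above is the cut condition for routing all supplies.

An integral flow gives a walk of length at most ℓ from each vertex of U to R, with each vertex used at most C(ℓ+1) times. The union of these walks has bounded degree. Take a breadth-first forest from R in this union. ∎

**Lemma 9.** A connected unbreakable simple graph S of bounded Euler genus has a connected unbreakable spanning subgraph of bounded degree.

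*Proof.* Embed S cellularly in a surface of bounded Euler genus g.

First, for x ≠ y, only boundedly many edges at x lie on faces incident with y. Indeed, suppose m corners at x belong to such faces. Draw internally disjoint curves from these corners to y. They divide the surface into at least m−g regions, each containing an edge at x. So S−{x,y} has at least m−g−1 components, and (U1) bounds m.

Orient S with bounded out-degree, and do the same for its vertex–face incidence graph. Call x *exceptional* for a face F if their incidence is directed from F to x. Join two vertices if they are exceptional for a common face. This auxiliary graph is a union of boundedly many graphs drawn in the surface, so it too can be oriented with bounded out-degree.

Each vertex x now selects those edges with head x that lie

* on a face F with x → F, or
* on a face incident with an auxiliary out-neighbour of x.

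The selected edges form a graph of bounded degree. Moreover, *all unselected edges on any one face have the same head*. Let E_x be the set of unselected edges with head x.

Call an edge set *even* if every facial walk uses its edges an even number of times in total. By Euler's formula, the cuts form a subspace of codimension g in the binary space of even sets. If an even set contains only unselected edges, then its intersection with each E_x is even.

Add a minimal set F of unselected edges to obtain a connected spanning subgraph S′. Each e ∈ F is a bridge of S′. It therefore determines a cut of S that contains only unselected edges and meets F only in e. Intersecting these cuts with E_x gives |F∩E_x| independent even subsets of E_x.

The cuts consisting of edges at x form a space whose dimension is the number of components of S−x, which is bounded. So |F∩E_x| is bounded, and S′ has bounded degree.

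Finally, take a bond of S′ with i edges, and let δ be the bond of S with the same sides. For all but at most 2i vertices x, no face meeting E_x contains a selected edge of δ. For these x, the set δ∩E_x is even.

The even subsets of a bond form a space of dimension at most g+1, so at most g+1 of these sets are nonempty. Hence at most 3i+g+1 vertices cover δ, and one side is bounded. Apply (U3). ∎

**Proposition 10.** Every unbreakable K_t-minor-free graph has a connected unbreakable subgraph of bounded degree and bounded Euler genus that contains all but boundedly many vertices.

*Proof.* By (U4) we may assume that the treewidth is large. Apply (C2) with r > q(3α+3). Each cell and each vortex bag is cut off by at most 3α+3 vertices from a side containing G₀. So all cells and bags have bounded size.

A *piece* is a component of G_i−Ω_i for a cell G_i. Keep all pieces, except that in each cell only one piece with three neighbours in Ω_i is kept. Let S₀ consist of

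* G₀ and the edges of cells with both ends in G₀;
* a spanning tree of each kept piece, with one edge to each of its neighbours in G₀;
* the paths P_j that lie in vortices.

Then S₀ embeds in the surface. We check that it is unbreakable.

Let X ⊆ V(S₀) be bounded. Let X₀ consist of X∩V(G₀) and the attachments in G₀ of all kept pieces and path interiors meeting X. Let X\* consist of A, X₀ and all vortex bags meeting X₀. These sets are bounded.

Two vertices of G₀ that are connected in G−X\* are also connected in S₀−X. A passage through a cell can be replaced by an edge or a kept piece. A passage through a vortex from w_a to w_b meets all intermediate bags, so none of w_a, …, w_b is in X₀. Consecutive vertices in this list are then connected in S₀−X, through P_j or through a cell.

By (U1), one component of S₀−X therefore contains all of V(G₀) outside a bounded set Y ⊇ X₀. Any further vertex outside this component lies in a piece or a path P_j with all attachments in Y. Such pieces are components of G−A−Y, so there are boundedly many. There are also boundedly many such paths. Thus S₀ is unbreakable.

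It remains to attach the missing vertices. By Euler's formula, any m cells with |Ω_i| = 3 together have at least m/(2+2α) vertices in G₀. By Hall's theorem, each such cell can be assigned to one of its three vertices so that every vertex receives boundedly many cells. Attach spanning trees of the omitted pieces at the assigned vertices.

For a vortex J, put R = V(J∩S₀). Suppose K ⊆ V(J)∖R has at most i neighbours in J. Then either |K| ≤ q(i+α) or |V(G₀)| ≤ q(i+α). In the second case J has at most q(i+α) bags. So Lemma 8(2) applies, and attaches all but boundedly many vertices of J by bounded trees.

The resulting graph still embeds, and it is unbreakable by (U2). Apply Lemma 9 to the underlying simple graph of its largest component. ∎

## 5. Proof of Theorem 4

Suppose the theorem fails for Γ and p.

### 5.1 Unbreakable counterexamples

For each n, choose a graph G_n with as few vertices as possible that has a vital linkage of order at most p and an n×n grid minor.

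Consider a separation of order i. One side, say A, meets at most i²+i branch sets of the grid. Up to renaming, the trace of the grid model on A has boundedly many descriptions in terms of i. A description records the boundary vertices of each branch set, their connections within A, and the required adjacencies. Each description is expressible in MSO, and so is the existence of a vital linkage of order at most p.

By (C4), we can replace A by a graph whose size depends only on Γ, p and i, preserving both properties. Minimality therefore bounds |A|. So all the G_n are q-unbreakable for one function q.

Apply Proposition 7 to two copies of the vital linkage. It shows that G_n has no K_t minor once n is large. Proposition 10 then gives arbitrarily large connected unbreakable subgraphs S_n ⊆ G_n of bounded degree.

Fix ρ and let n be large. Apply Lemma 8(1) to a ball of radius ρ in S_n, with R its outermost layer. The hypothesis holds independently of ρ, since the ball contains less than half of S_n. So the pathwidth of the ball tends to infinity with ρ. We conclude:

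**(∗)** For every d there is b such that, as n grows, G_n contains arbitrarily many disjoint connected simple subgraphs with at most b vertices and pathwidth at least d.

### 5.2 Tubes

Let L be a vital linkage of order at most p, shifted to be null. Edges outside L are *chords*. Subdividing an edge of L into null edges preserves vitality, and we do so when convenient.

A *tube* consists of disjoint directed subpaths of L, called *tracks*, and disjoint subgraphs F₁, …, F_N with all vertices inside the tracks. We require that

* every track meets every F_j, and meets F_j before F_{j+1};
* the F_j are isomorphic by maps preserving labels, tracks and order along tracks.

The direction of a track need not agree with that of L. Cutting the tracks between consecutive F_j divides the tube into *sections*. The *track graph* joins two tracks if a chord of F₁ joins them. A tube is *long* if N is sufficiently large in terms of Γ, p and the size of F₁.

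*Any sufficiently large family of disjoint subgraphs of bounded size contains the subgraphs of a long tube.*

To see this, order the vertices along the paths of L, and number the vertices of each subgraph. By Ramsey's theorem, we may make the following constant: the labelled isomorphism type, the path of L containing each numbered vertex, and the relative order of the vertices of F_i∪F_j for i<j.

The vertices with a given number then form a monotone sequence. Two such sequences either occupy disjoint intervals, or run in the same direction and alternate. The classes of alternating sequences span the tracks. After discarding the first and last subgraph, we also have:

**(T0)** A subpath of L that joins two vertices of F_j, and meets no other member of the original family, lies in one track.

Long tubes have three further properties. Let s be the number of tracks.

**(T1)** *The tracks are the only system of s disjoint paths from the start of a section to its end. Consequently a section has pathwidth at most s.*

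Another system would define a permutation of the tracks together with s values, that is, an element of the finite wreath product Γ ≀ Sym(s). Repeating it in s!|Γ|^s consecutive sections gives the identity. This yields a different linkage equivalent to L, contrary to vitality.

For the pathwidth bound, sweep a front through the section, with one vertex on each track. Suppose every front vertex not yet at the end had a chord to a vertex ahead of the front. Following these chords would give a cycle of tracks, and switching along this cycle would give another system of paths. So some front vertex can be replaced by its successor. This produces bags of size s+1.

For the next property, let D be a subtree of the track graph. Fix a chord of F₁ for each edge of D, together with its counterparts in the other sections. Choose φ: V(D) → Γ so that these chords from track a to track b have label φ(a)⁻¹φ(b). Every path from a track a to a track b that uses only the tracks and fixed chords of D then has value φ(a)⁻¹φ(b).

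The ends of the tracks of D are *ports*. Deleting the interiors of these tracks from L leaves the *outside paths*. Put c = 2p|Γ|.

**(T2)** *A matching on a subset of the ports can be realized by disjoint paths in the tracks and fixed chords of D in each of these cases:*

* *(a) D is a path, and the matching is non-crossing when the tracks are drawn in parallel across a rectangle.*
* *(b) The matching uses at most c ports, and D is either a star with 2c leaves, or a path on 2c+1 vertices with an extra leaf at its middle.*

Sweep along the tube, representing the paths by tokens on tracks. In one section we may move a token to an adjacent empty track, join and remove two adjacent tokens, or create a joined pair on adjacent empty tracks.

In (a), join the pairs of initial ports, innermost first, and treat the final ports symmetrically. Slide the remaining tokens into place, preserving their order. In (b), at most c tokens can be rearranged arbitrarily, through the centre of the star or by exchanging consecutive tokens at the extra leaf. So any matching is possible.

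**(T3)** *The track graph has maximum degree less than 2c, and the middle vertex of every path on 4c+1 vertices in it has degree 2.*

Otherwise it contains a tree D as in (T2b). For the second assertion, number the path from −2c to 2c. If the third neighbour of 0 is k with 2 ≤ |k| ≤ c, start one leg at k and use a path neighbour of 0 as the extra leaf. In every other case, use the third neighbour as the extra leaf.

Now follow each path of L. On entering a track a of D, jump to the exit of the last track b of D on this path with φ(b) = φ(a), and continue. There are at most |Γ| jumps per path, so at most c ports are used. By (T2b), the jumps can be realized by disjoint paths of value 1. The new linkage is equivalent to L and omits an outside path, a contradiction.

By (∗), (T1) and (T3), for every h some vital linkage has a long tube whose track graph contains a path D = T₁…T_h. Fix one for each h.

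### 5.3 The outside paths form boundedly many parallel families

For a port x, let π(x) be the port at the other end of its outside path, if there is one. A *gap* is a pair of ports on consecutive tracks of D, both initial or both final. A gap {x,y} is *regular* if {π(x),π(y)} is a different gap.

**Claim.** The number of irregular gaps is bounded independently of h.

*Proof.* Suppose there are very many. Consider one, with x on T_a and y on T_{a+1}. After discarding boundedly many gaps, we may assume that π(x) and π(y) exist, on tracks T_b and T_{b′}, and that a, b, b′ are more than 2c+1 away from 1 and h.

Let I be the set of indices within 2c+1 of a, b or b′. Let F′ consist of the fixed chords between T_i and T_{i+1} in the first 4c sections, for all i with i, i+1 ∈ I.

Each index belongs to boundedly many of the sets I. So very many of the sets I are pairwise disjoint, and their subgraphs F′ yield a new long tube. Consider the F′ in a middle section of this tube. By (T0), each T_i with i ∈ I lies in one new track, which we call [i]. Also [a] = [b] and [a+1] = [b′].

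By (T1), no chord of F′ has both ends on one new track, and no two chords between the same two new tracks cross. Hence, for i, i+1 ∈ I, the old directions of T_i and T_{i+1} either both agree or both disagree with the new directions.

Next we show that

**(†)** [i] ≠ [j] whenever 0 < j−i ≤ 4c and {i, …, j} ⊆ I.

Take a counterexample with j−i minimum. By symmetry, assume that T_i precedes T_j on their new track. For i ≤ k < j, choose a chord e_k from T_k to T_{k+1}. Using different old sections, arrange that e_k leaves each intermediate T_k before e_{k−1} arrives, in the new direction. Switching from [k] to [k+1] along every e_k contradicts (T1). This proves (†).

By (†) and (T3), the only neighbours of [b] in the new track graph are [b−1] and [b+1]. The same holds for b′. So [a+1] = [b+ε] and [a] = [b′+ε′] for some ε, ε′ ∈ {−1,1}.

Reverse all new directions if necessary, so that x and y are the forward ends of T_a and T_{a+1}. Then T_b is the next old track after T_a on [a], and T_{b′} is the next after T_{a+1} on [a+1].

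By (†), b+ε ≠ a+1 and b′+ε′ ≠ a. As chords do not cross, T_{b+ε} is T_{b′} or comes later, and T_{b′+ε′} is T_b or comes later. They cannot both come later, since the corresponding chords would cross. Thus |b−b′| = 1.

The ports π(x) and π(y) are the backward ends of T_b and T_{b′}, so they form a gap. This gap differs from {x,y}, because b ∉ {a,a+1}. So {x,y} is regular, a contradiction. ∎

### 5.4 The contradiction

Divide the ports, in cyclic order around the rectangle, into maximal runs joined by regular gaps. There are boundedly many runs. Each is either a single port whose outside path leads to an end of L, or is mapped monotonically by π onto another run. A run cannot be mapped onto itself, since π would then fix a port or a regular gap.

Record the cyclic order of the runs, their pairing, and the directions in which paired runs are matched. For each port leading to an end of L, record its φ-value and the name of that end. There are finitely many possible records. In addition, each pair of runs gives a word over Γ×Γ, listing the φ-values at the two ends of its outside paths.

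By Higman's lemma, there are h<h′ with the same record such that each word for h is a subsequence of the corresponding word for h′. So the ports for h embed into those for h′, preserving cyclic order, π, φ and the names of the ends of L.

The tracks for h form a non-crossing matching between ports of equal φ-value. Realize the image of this matching in the tube for h′, using (T2a). Together with the corresponding outside paths, and the paths of L that avoid D, this gives an equivalent linkage. It omits an outside path because h<h′. This contradicts vitality and proves Theorem 4. ∎

## 6. Rerouting into a spanning subgraph

The next lemma is a standard pumping argument; compare [18] and [8].

**Lemma 11.** Let m be large in terms of Γ, p and s. Let (A_i,B_i), for 1 ≤ i ≤ m, be separations of order s with A_i increasing and B_i decreasing. Let Q consist of s disjoint paths from the first separator to the last. Then every linkage L of order at most p is equivalent to one contained in G[A_i] ∪ Q ∪ G[B_j], for some i<j.

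*Proof.* Make Q null. Each of its paths meets each separator exactly once, so separator vertices can be named by these paths.

For each i, record the position of each end of L: strictly on one side, or at a named separator vertex. Record also the ends, value and separator vertices of each component of L∩G[A_i]. There are boundedly many records, so two indices i<j have the same one.

Replace the nontrivial components of L∩G[A_j] by those of L∩G[A_i]. Prolong their ends along Q from the i-th separator to the j-th. This gives the required linkage. ∎

Call Z *well-linked* in W if, for every s, no set of fewer than s vertices meets all paths in W between two s-subsets of Z.

**Lemma 12.** For every p there are k and n with the following property. Let W₁, …, W_n be disjoint connected subgraphs of G, and let Z_j be a well-linked k-set in W_j. Then every linkage of order at most p is equivalent to one that misses a vertex of Z = ⋃Z_j.

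*Proof.* Suppose every linkage equivalent to L contains Z. Put W = ⋃W_j. Choose L in its equivalence class with as few edges outside W as possible, as in the usual applications of the unique linkage theorem. We may assume G = L∪W.

Extend L∩W to a spanning forest F of W, with exactly one component of L∩W in each tree. Make the forest L∪F null, and contract F to obtain G°. The image of L is spanning, and its edges are those of L outside W.

Any equivalent linkage in G° lifts to G, so by minimality it uses all these edges. Thus the image of L is vital. By Theorem 4, G° has a tree decomposition with bags of size at most some w = w(Γ,p). Put k = w(2w+3).

Deleting a bag leaves at most w+p components, because G° has a spanning linkage of order at most p. Descend the decomposition tree. At each step, delete the next bag from the current component, and pass to the component containing the most images of the W_j. If the current component contains a images, the next contains at least (a−w)/(w+p). Eventually it contains none.

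For large n, we can therefore select a long sequence C₁ ⊃ C₂ ⊃ … with |N(C_i)| ≤ w, along which the number of images drops by more than w at each step. Each set C_i∖(C_{i+1}∪N(C_{i+1})) then contains the image of some W_j. Keep one such W_j for each i.

Let J be the union of L and the kept W_j, with the edges of L in the other W_j contracted. Linkages in J lift to G. The graph J has a long chain of separations of order at most w, with a kept W_j strictly between any two consecutive ones.

We may assume that these separations all have the same order s, and that s disjoint paths join the first separator to the last. To arrange this, suppose the orders are at most s, and divide the chain into long blocks. If some block has s such paths, use that block. Otherwise Menger's theorem gives a separation of smaller order between the first and last separations of each block. Take these from alternate blocks and use induction on s.

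Consider the part of J between two consecutive separators, containing W_j. We claim that it has s disjoint paths between the separators that miss a vertex of Z_j.

If not, take any s such paths. One contains 2s+3 vertices of Z_j; let z be the middle one. By Menger's theorem, there is an s-set containing z that separates the two separators. It meets each of the paths exactly once. So it separates the s+1 earlier vertices from the s+1 later ones, contrary to well-linkedness. This proves the claim.

Concatenate these path systems to form Q, and apply Lemma 11. The resulting linkage misses a vertex of Z, a contradiction. ∎

**Proposition 13.** Let G′ be an unbreakable subgraph of a Γ-labelled graph G that contains all but boundedly many vertices. Then every linkage of bounded order in G is equivalent to one with boundedly many edges outside G′.

*Proof.* By (U2) we may assume that G′ is spanning. Choose an equivalent linkage L with as few edges outside G′ as possible, and let Z be the set of ends of these edges. Every equivalent linkage in G′∪L contains Z.

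Take k and n from Lemma 12, and θ from (C3) for g = kn. Let G′ be q′-unbreakable, and suppose |Z| > 3q′(θ). The separations of G′ of order less than θ, directed away from their side of size at most q′(θ), form a tangle. No small side contains Z.

Divide the grid given by (C3) into n strips of k rows. In each strip, the k roots are well-linked: fewer than s vertices miss a column, and also one of any s rows. This contradicts Lemma 12 in G′∪L. So Z is bounded. ∎

## 7. Proof of Theorem 3

Let L and M be the two linkages. By Proposition 7, we may assume that G has no K_t minor. By Propositions 10 and 13 and (R), we may assume that G is connected, has bounded degree, and is cellularly embedded in a surface Σ of bounded Euler genus.

We use a form of Erdős's maximum-cut argument.

**(B)** *For any labelling of G by a group Θ of bounded order, some shift makes the null edges form a connected unbreakable spanning subgraph.*

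Choose a shift φ with as many null edges as possible. Replacing φ by gφ on a vertex set A preserves the null edges on each side. Each edge across the cut becomes null for exactly one g ∈ Θ. So at least a 1/|Θ| fraction of every cut is null, and (U3) gives (B).

**Step 1: remove the labels and the genus.** Label the edges by H₁(Σ;ℤ₂) so that each cycle receives its homology class. Apply (B) with Θ = Γ × H₁(Σ;ℤ₂).

All cycles of the resulting subgraph are null-homologous modulo 2. Its regular neighbourhood therefore has zero intersection form, and is a sphere with holes. By Proposition 13 and (R), we may assume that G is planar and null. Equivalence now depends only on the ends of the paths.

**Step 2: put all ends on one face.** Draw G on the sphere and fix a point o in a face. For each end v of L or M, choose a point o_v in a face incident with v, and a curve from o to o_v avoiding the vertices. Label each edge by the parities of its crossings with these curves, and apply (B).

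No cycle of the resulting subgraph separates o from any o_v. So all these points lie in one face, which we take as the outer face. Restore all edges not drawn in that face. The ends of L, of M and of all missing edges now lie on the outer face. By Proposition 13 and (R), we may assume that all ends of L and M lie on the outer face of G.

**Step 3: push L towards the outer face.** Draw G inside a closed disc. Extend the nontrivial paths of L to the boundary by disjoint arcs in the outer face. Fix another boundary point. For each nontrivial path P, let D_P be the closed side of its extension that does not contain this point. Choose L in its equivalence class to minimize the total area of the D_P.

Let e be an edge of P, and let F be the face on the D_P side of e. Then F is the outer face, or is incident with another path of L. Otherwise we could reroute P along the boundary of F, avoiding e, and shrink D_P.

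Such another path P′ lies in D_P. It is either a single vertex on the outer face, or satisfies D_{P′} ⊊ D_P. Since degrees are bounded, induction on this nesting shows that every face incident with L is at bounded dual distance from the outer face.

**Step 4: peel off the outer layers.** Delete the edges incident with the outer face, and let G₁ be a largest remaining component. Contracting the components in G gives an outerplanar graph, so G has treewidth at most 3|V(G₁)|. By (U4), we may assume that G₁ is large, since otherwise G has bounded size and we are done.

For each component C of G−V(G₁), the edges leaving C form a bond consisting of outer edges. A bond is a cycle of the dual, so it has at most two outer edges. Thus C has bounded size.

A bond of G₁ with i edges extends to a bond of G, by adding each such C to a side containing one of its neighbours. Only outer edges are added to the cut, so the new bond has at most i+2 edges. By (U3), G₁ is unbreakable.

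Repeat this a bounded number of times. Each round absorbs the next layer of faces, in dual distance, into the outer face. By Step 3, we obtain a connected unbreakable subgraph G\* disjoint from L, and every vertex of G is at bounded distance from G\*.

**Step 5: reroute M.** Let F be a breadth-first forest rooted at V(G\*). Its trees have bounded size, so G\*∪F is an unbreakable spanning subgraph. By Proposition 13, reroute M to have boundedly many edges outside it.

A path in G\*∪F uses edges of at most two trees of F. So M now has boundedly many vertices outside G\*. Hence L and M have boundedly many common vertices. ∎

## 8. Proofs of Theorem 1 and Corollary 2

**Lemma 14.** Theorem 1 holds for q-unbreakable hosts, with a bound depending also on q.

*Proof.* We build a packing one copy at a time, keeping the number of vertices used twice bounded. Given such a packing, let Y consist of its branch vertices and the vertices used twice. If Y meets all copies, we are done.

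Otherwise take a copy O avoiding Y, and let Y′ consist of Y and the branch vertices of O. Deleting Y′ from the union of the old copies leaves a linkage M of bounded order. Also L = O−Y′ is a linkage of bounded order. Reroute L and M in G−Y′ by Theorem 3.

Ends and values are preserved, so every copy remains a copy. A vertex outside Y′ lies in at most one old copy, and possibly in the new one. The same holds in Y′∖Y, and the new copy avoids Y. So we have a larger packing, again with boundedly many vertices used twice. After at most k steps we are done. ∎

*Proof of Theorem 1.* Suppose the theorem fails. Choose a failing pattern H with the least number m of components, and then the least k. Clearly k ≥ 2. Let c₀ be a valid bound for H and k−1, and also for k and every nonempty proper union of components of H.

Write τ for the minimum size of a set meeting all copies. For each n, choose a host G_n with as few vertices as possible that has no k-packing and has τ(G_n) ≥ n.

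Fix i, put ℓ = i+2^m c₀, and let n > ℓ+2c₀. Let (A,B) be a separation of G = G_n of order i. We show that one side has size bounded independently of n.

Divide the components of H into two nonempty parts H₁ and H₂. There cannot be both a k-packing of H₁ in A∖B and one of H₂ in B∖A. So c₀ vertices meet all copies that split in this way. Hence some set X₀ ⊇ A∩B, of size at most ℓ, meets every copy not contained in A∖B or B∖A.

One strict side, say B∖A, must have τ > c₀. It contains a (k−1)-packing, so A∖B contains no copy. Thus **X₀ meets every copy that meets A.**

Let ρ bound the quantifier ranks of the MSO statements "there is a k-packing" and "the set X meets every copy". Replace G[A] by a smallest host of the same type of rank ρ+ℓ. Call its vertex set A′, and call the resulting host G′. By (C4), |A′| is bounded independently of n, and G′ has no k-packing.

We claim that τ(G′) ≥ τ(G). Let X′ meet all copies in G′.

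* If |X′∩A′| ≥ ℓ, then X₀∪(X′∖A′) meets all copies in G, and is no larger than X′.
* Otherwise, equality of types gives a set X_A ⊆ A of size |X′∩A′| such that the two sides, marked by X_A and X′∩A′, have the same type of rank ρ. By (C4), X_A∪(X′∖A′) meets all copies in G.

So τ(G′) ≥ n, and minimality gives |A| ≤ |A′|.

By (U5), all the G_n are q-unbreakable for one function q. Lemma 14 now bounds τ(G_n), a contradiction. ∎

*Proof of Corollary 2.* Theorem 1 extends to any finite set of patterns, by taking the union of the hitting sets. Items 2, 3 and 4 follow by using, respectively:

* Γ = ℤ₂, with every edge of the host labelled by its generator;
* a loop as the pattern, with Γ = Γ₁×…×Γ_t;
* an edge as the pattern, with ends rooted in S and T. If the identity is an allowed value, add a one-vertex pattern rooted in S∩T.

For item 1, recall the definition of an odd H-model. It consists of disjoint trees T_v for v ∈ V(H), an edge joining T_u and T_v for each uv ∈ E(H), and a 2-colouring that is proper on the trees and makes the joining edges monochromatic.

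In a minimal model, every leaf is an end of a joining edge. Suppress the degree-2 tree vertices that are not ends of joining edges, and record the parities of the resulting paths. This gives one of finitely many ℤ₂-patterns.

Conversely, any copy of such a pattern is an odd H-model. Each joining edge has become a path of odd length, and we absorb its interior into one of the two trees. So item 1 follows from Theorem 1. ∎
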